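# The sharp rate of accumulation of negative eigenvalues that forces absolutely continuous spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\lambda_j^\pm$ be the negative eigenvalues of $-\Delta\pm V$ on $\mathbb R^d$, $d\ge2$. Safronov proved that the absolutely continuous spectrum fills $[0,\infty)$ if $V$ is bounded and $\sum_j|\lambda_j^\pm|^{1/2}<\infty$. We show that $\sum_j j^{1/d-1}|\lambda_j^\pm|^{1/2}<\infty$ suffices, and that this condition is exactly optimal. In particular, the exponent $1/2$ can be replaced by any $\gamma<d/2$, but not by $d/2$. We also obtain infinite multiplicity, and we need $V$ to be only locally bounded.

## 1. Introduction

Throughout, $d\ge2$ and $V\in L^\infty_{\rm loc}(\mathbb R^d)$ is real. Put
$$q_V[\varphi]=\int\big(|\nabla\varphi|^2+V|\varphi|^2\big)\,dx .$$
When $q_{\pm V}$ is bounded below on $C_c^\infty(\mathbb R^d)$, we write $H_\pm=-\Delta\pm V$ for the Friedrichs extension. When its negative spectrum is discrete, $\lambda_1^\pm\le\lambda_2^\pm\le\dots$ are its negative eigenvalues, with multiplicity. A finite list is continued by zeros.

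### Previous results

Damanik and Killip [DK] showed in one dimension that the negative spectra of $H_+$ and $H_-$ together control the positive spectrum. Killip, Molchanov and Safronov [KMS] proved that discreteness of both negative spectra forces $[0,\infty)$ to lie in the spectrum. For the absolutely continuous (a.c.) spectrum, the best result known to me is the following.

> If $V$ is bounded and $\sum_j\big(|\lambda_j^+|^{1/2}+|\lambda_j^-|^{1/2}\big)<\infty$, then the a.c. spectra of $H_\pm$ are essentially supported on $[0,\infty)$.

This is due to Damanik and Remling [DR] for $d=1$ and to Safronov [S1, S2, S3] for all $d$. The multidimensional proofs use a trace inequality of the type in [LNS]. That inequality contains $\sum|\lambda_j|^{1/2}$, so it gives nothing when this sum diverges.

Among results with direct hypotheses on $V$, Denisov [D2] proved $\operatorname{spec}_{ac}(H_+)=[0,\infty)$ for $V=\operatorname{div}Q$ on $\mathbb R^3$, where $Q\in C^1$ and $\sum_n\sup_{n<|x|<n+1}(|Q|^2+V^2)<\infty$. Simon conjectured that $\int V^2|x|^{1-d}dx<\infty$ implies a.c. spectrum of infinite multiplicity. Becker and Yang [BY] recently disproved this.

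### New results

We say that $H=-\Delta+V$ has **full a.c. spectrum** if both of the following hold.

* The a.c. part of $H$ is unitarily equivalent to $-\Delta$. That is, it is essentially supported on $[0,\infty)$ and has infinite multiplicity almost everywhere there.
* There is a bounded, compactly supported $f$ whose spectral measure satisfies $\int_I\log\mu_f'(\lambda)\,d\lambda>-\infty$ for every compact interval $I\subset(0,\infty)$.

**Theorem 1.** *Suppose that $H_\pm$ are bounded below, have discrete negative spectra, and*
$$\sum_{j\ge1}j^{\frac1d-1}\Big(|\lambda_j^+|^{1/2}+|\lambda_j^-|^{1/2}\Big)<\infty. \tag{1}$$
*Then $H_+$ and $H_-$ have full a.c. spectrum.*

*More generally, $H_+$ has full a.c. spectrum if it is bounded below with discrete negative spectrum, and the hypotheses above hold for the Dirichlet operators $-\Delta\pm V$ on some nonempty open cone.*

No slower rate suffices, even if one of the two operators has no negative spectrum.

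**Theorem 2.** *Let $\kappa_1\ge\kappa_2\ge\dots>0$ and $\sum_j j^{1/d-1}\kappa_j=\infty$. Then there is a smooth radial $V$, tending to zero at infinity, such that $H_+\ge0$, $|\lambda_j^-|^{1/2}\le\kappa_j$ for all $j$, and neither $H_+$ nor $H_-$ has any a.c. spectrum.*

**Corollary 3.** *Each of the following implies that $H_\pm$ have full a.c. spectrum.*

(a) *$H_\pm$ are bounded below with discrete negative spectra, and $\sum_j(|\lambda_j^+|^\gamma+|\lambda_j^-|^\gamma)<\infty$ for some $0<\gamma<d/2$.*

(b) *$V=\operatorname{div}A+V_1$ with $|A|^2+|V_1|\in L^p(\mathbb R^d)$ for some $d/2<p<d$.*

*For $\gamma=d/2$ in (a), and for $p=d$ in (b), the a.c. spectrum can be empty.*

Theorem 1 follows from a general criterion. Let $\mathbb S$ be the unit sphere. For $\Sigma\subset\mathbb S$ put $\Gamma(\Sigma)=\{r\theta:r>0,\ \theta\in\Sigma\}$.

**Theorem 4.** *Let $\Sigma\subset\mathbb S$ be open and nonempty. Then $H=-\Delta+V$ has full a.c. spectrum under the following two hypotheses.*

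**(H1)** *There is a continuous $W\ge0$, tending to zero at infinity, such that $q_V[\varphi]\ge-\int W|\varphi|^2$ on $C_c^\infty(\mathbb R^d)$ and, for every $M>0$,*
$$\int_\Sigma\int_0^\infty g_M(r,\theta)\,dr\,d\theta<\infty,\qquad g_M(r,\theta):=\max_{\omega\in\mathbb S}\Big(MW(r\omega)-\tfrac14|\omega-\theta|^2\Big)_+ . \tag{2}$$

**(H2)** *There is $W_1\ge0$ with $\int_{\Gamma(\Sigma)}W_1|x|^{1-d}dx<\infty$ such that $q_{-V}[\varphi]\ge-\int W_1|\varphi|^2$ on $C_c^\infty(\Gamma(\Sigma))$.*

Taking $W=W_1=|Q|^2$ extends Denisov's result above to all $d\ge2$, with infinite multiplicity and with no decay assumption on $\operatorname{div}Q$.

### Method

As in Denisov [D1, D2], we construct an analytic amplitude of the resolvent which has a harmonic majorant and is not identically zero. The new ingredient is to replace the phase $|x|$ by a phase $\rho$ adapted to the regions that carry negative spectrum. An Agmon estimate [A] with complex exponent then bounds the amplitude up to the spectrum. Condition (1) ensures that $|x|-\rho$ stays bounded on average over directions.

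I recall the use of positivity and Jensen's inequality at negative energy from Denisov and Kupin [DKu]. The local length scale in Section 5 is a multidimensional relative of the interval construction in [DR]. Hypotheses on a cone appear in [SS]. The probabilistic step in Section 6 follows Kiselev, Last and Simon [KLS].

Sections 2–4 prove Theorem 4 and assume (H1) and (H2). By (H1) and the min–max principle, $H\ge-\|W\|_\infty$ and the negative spectrum of $H$ is discrete. Sobolev spaces are denoted by $\mathcal H^k$.

## 2. The phase and the upper bound

Fix $a>0$. Put $w=W/a^2$ and $g=g_{1/a^2}$. Choose $r_0\ge1$ such that $w\le1/8$ for $|x|\ge r_0$. By (2),
$$h(\theta):=r_0+\int_{r_0}^\infty g(r,\theta)\,dr$$
belongs to $L^1(\Sigma)$. For $|x|\ge r_0$ define
$$\rho_\theta(x)=\frac{|x|+x\cdot\theta}2-r_0-\int_{r_0}^{|x|}g(r,\theta)\,dr .$$
For a closed spherical cap $E\subset\Sigma$ of positive radius, let $\rho_E=\max_{\theta\in E}(\rho_\theta)_+$ on $|x|\ge r_0$, and $\rho_E=0$ on $|x|<r_0$.

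**Lemma 5.** *The function $\rho_E$ is Lipschitz and satisfies*
$$|\nabla\rho_E|^2\le1-w\quad\text{a.e. on }|x|>r_0, \tag{3}$$
$$0\le\rho_E(x)\le\max_{\theta\in E}\frac{|x|+x\cdot\theta}2\le|x|,\qquad \rho_E(r\theta)\ge r-h(\theta)\quad(\theta\in E). \tag{4}$$

*Proof.* The inequalities (4) are immediate from the definition. Let $x=r\omega$ with $r>r_0$, and put $c=(1+\omega\cdot\theta)/2=1-|\omega-\theta|^2/4$. Since $g$ is continuous, $\rho_\theta$ is $C^1$, and
$$\nabla\rho_\theta=\tfrac12(\omega+\theta)-g\omega,\qquad|\nabla\rho_\theta|^2=c-2cg+g^2 .$$
Here $0\le g\le1/8$ and $g\ge w(x)-(1-c)$. If $c\ge3/4$, then $|\nabla\rho_\theta|^2\le c-g\le1-w$. If $c<3/4$, then $|\nabla\rho_\theta|^2\le3/4+1/64\le1-w$.

Thus, on any ball $B\subset\{|x|>r_0\}$, all the $(\rho_\theta)_+$ are Lipschitz with constant $\sup_B\sqrt{1-w}$, and so is $\rho_E$. Shrinking $B$ gives (3). Finally, $\rho_\theta\le0$ on $|x|=r_0$, so the two definitions of $\rho_E$ agree there. ∎

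The set
$$D=\{s\in\mathbb C:\ \operatorname{Re}s>0,\ |s|>a,\ -s^2\notin\operatorname{spec}H\}$$
is open and connected, since the last condition removes only finitely many points. We write $\sigma=\operatorname{Re}s$.

**Lemma 6.** *Let $\rho=\rho_E$. Let $f\in L^2$ have compact support, with $\rho\le P$ on that support. Let $s\in D$ and $u=(H+s^2)^{-1}f$. Then for $R\ge2/\sigma$,*
$$\frac1R\int_{|x|<2R}e^{2\sigma\rho}|u|^2dx\le C\sigma\Big(\|u\|^2+(1+P)e^{2\sigma P}\|f\|\,\|u\|\Big),$$
*where $C$ depends only on $a$ and $\|W\|_\infty$.*

*Proof.* Put $\varepsilon=1/(\sigma R)\le1/2$ and
$$\psi=\min\{(1-\varepsilon)\rho,\ (3R-|x|/2)_+\},\qquad v=e^{s\psi}u .$$
The function $\psi$ is Lipschitz and has compact support. It vanishes for $|x|\le r_0$ and equals $(1-\varepsilon)\rho$ for $|x|<2R$. Where $w\le1/8$, both $1-(1-\varepsilon)^2(1-w)$ and $3/4$ are at least $w+\varepsilon$. So (3) gives
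$$1-|\nabla\psi|^2\ge\varepsilon+w\,1_{\{|x|>r_0\}}\quad\text{a.e.} \tag{5}$$

Let $q$ be the closed form of $H$. We have $u\in\mathcal H^2_{\rm loc}$, because $\Delta u\in L^2_{\rm loc}$. Both $v$ and $e^{2\sigma\psi}u$ differ from $u$ by compactly supported $\mathcal H^1$ functions. Hence they lie in the form domain, and
$$q[u,e^{2\sigma\psi}u]-q[v]=\int\big(\nabla u\cdot\nabla(e^{2\sigma\psi}\bar u)-|\nabla v|^2\big)dx ,$$
where the integrand has compact support. Since $u=e^{-s\psi}v$ and $e^{2\sigma\psi}\bar u=e^{s\psi}\bar v$, the integrand equals
$$-s^2|\nabla\psi|^2|v|^2+2is\,\nabla\psi\cdot\operatorname{Im}(\bar v\nabla v).$$
Insert this in $q[u,e^{2\sigma\psi}u]+s^2\|v\|^2=\int e^{2\sigma\psi}f\bar u$, multiply by $\bar s$, and take real parts. The first-order term disappears:
$$\sigma\Big(q[v]+|s|^2\int(1-|\nabla\psi|^2)|v|^2\Big)=\operatorname{Re}\Big(\bar s\int e^{2\sigma\psi}f\bar u\Big). \tag{6}$$

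We have $|s|^2w\ge W$, and $v=u$ on $|x|\le r_0$. By (H1) and (5), the left side of (6) is therefore at least
$$\sigma\big(\varepsilon|s|^2\|v\|^2-\|W\|_\infty\|u\|^2\big).$$
For the right side, the identity $\int f\bar u=q[u]+s^2\|u\|^2$ gives
$$\operatorname{Re}\Big(\bar s\int f\bar u\Big)=\sigma\big(q[u]+|s|^2\|u\|^2\big)\le\sigma\big(\|f\|\|u\|+2|s|^2\|u\|^2\big).$$
Also $0\le e^{2\sigma\psi}-1\le2\sigma Pe^{2\sigma P}$ on the support of $f$. Dividing (6) by $\sigma|s|^2$, we obtain
$$\varepsilon\|v\|^2\le C\big(\|u\|^2+(1+P)e^{2\sigma P}\|f\|\|u\|\big).$$
It remains to note that $1/R=\sigma\varepsilon$ and that $e^{2\sigma\rho}|u|^2\le e^4|v|^2$ for $|x|<2R$. ∎

For each cap $E$, fix a real $\eta\in C^\infty(\mathbb S)$ supported in $E$ with $\int\eta^2=1$. Then
$$d\nu_R=\frac2R\Big(2-\frac rR\Big)\eta(\theta)^2\,dr\,d\theta$$
is a probability measure on $[R,2R]\times E$. Define the amplitude
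$$F_{E,R}(s,f)=\int e^{s\rho_E(r\theta)}\,r^{\frac{d-1}2}u(r\theta)\,d\nu_R,\qquad u=(H+s^2)^{-1}f .$$
It is linear in $f$ and holomorphic in $s\in D$. By the Cauchy–Schwarz inequality and Lemma 6,
$$|F_{E,R}(s,f)|^2\le C\sigma\Big(\|u\|^2+(1+P)e^{2\sigma P}\|f\|\|u\|\Big)\qquad(R\ge2/\sigma), \tag{7}$$
where $C$ now also depends on $\eta$.

## 3. The lower bound at one negative energy

Fix a real $s_0>a$ with $s_0^2>\|W\|_\infty$. For $L\ge1$ put
$$f_{E,L}(r\theta)=r^{-\frac{d-1}2}\,1_{[L,L+1]}(r)\,1_E(\theta).$$
Its $L^2$ norm does not depend on $L$.

**Lemma 7.** *There is $c_0>0$ such that $F_{E,R}(s_0,f_{E,L})\ge c_0e^{s_0L}$ for all $L\ge1$ and $R\ge L+1$.*

*Proof.* Write $s=s_0$, $f=f_{E,L}$ and $u=(H+s^2)^{-1}f$. Since $H+s^2$ is strictly positive, its inverse preserves positivity by the Beurling–Deny criterion. So $u\ge0$. As $f$ and $V$ are locally bounded, elliptic regularity and the strong maximum principle give $u\in C^1$ and $u>0$.

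Let $\phi$ be the continuous function that vanishes outside $[L,2R]$, equals $1$ on $[L+1,R]$, and is linear on $[L,L+1]$ and on $[R,2R]$. Put
$$\Phi(r\theta)=r^{-\frac{d-1}2}\phi(r)\eta(\theta).$$
This is a Lipschitz function with compact support in $\Gamma(\Sigma)$, so (H2) applies to it by mollification. With constants independent of $L$ and $R$,
$$\|\nabla\Phi\|^2=\int\Big(\phi'-\frac{d-1}{2r}\phi\Big)^2dr+\|\nabla_{\mathbb S}\eta\|^2\int\frac{\phi^2}{r^2}dr\le C,$$
and therefore
$$q_V[\Phi]=2\|\nabla\Phi\|^2-q_{-V}[\Phi]\le2\|\nabla\Phi\|^2+\int W_1\Phi^2\le C. \tag{8}$$

Test the equation for $u$ against $\Phi^2/u$. With $X=\Phi\nabla u/u-\nabla\Phi$, this gives Picone's identity
$$\int\frac{f\Phi^2}u=q_V[\Phi]+\int\big(s^2\Phi^2-|X|^2\big).$$
Let $\hat x=x/|x|$. From $|X+s\Phi\hat x|^2\ge0$ we get
$$\int\frac{f\Phi^2}u\le q_V[\Phi]+2s\int\big(s\Phi^2+\Phi\,X\cdot\hat x\big). \tag{9}$$

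Set $Y=\log\big(r^{(d-1)/2}u\big)+s(r-L)$. A direct computation gives
$$s\Phi^2+\Phi\,X\cdot\hat x=r^{1-d}\eta^2\big(\phi^2\partial_rY-\phi\phi'\big).$$
Since $\int\phi\phi'\,dr=0$, integration by parts in $r$ shows that the last integral in (9) equals
$$\int Y\,d\nu_R-\int_{\mathbb S}\int_0^12t\,Y\eta^2\,dt\,d\theta,\qquad t=r-L .$$
The left side of (9) is at least $\int_{\mathbb S}\int_0^1t^2e^{-Y}\eta^2\,dt\,d\theta$. Together with (8), this yields
$$2s\int Y\,d\nu_R\ge-C+\int_{\mathbb S}\int_0^1\big(t^2e^{-Y}+4stY\big)\eta^2\,dt\,d\theta .$$
Now $\min_{y\in\mathbb R}(t^2e^{-y}+4sty)=4st\big(1+\log\frac t{4s}\big)$, which is bounded for $0<t\le1$. Hence $\int Y\,d\nu_R\ge-C'$, uniformly in $L$ and $R$.

By (4) and Jensen's inequality,
$$F_{E,R}(s,f)\ge\int e^{Y+sL-sh(\theta)}d\nu_R\ge\exp\Big(sL-C'-s\int h\eta^2d\theta\Big).$$
The last integral is finite because $h\in L^1(\Sigma)$. ∎

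## 4. Proof of Theorem 4

Fix $n\ge1$ and pairwise disjoint closed caps $E_1,\dots,E_n\subset\Sigma$. Put $f_i=f_{E_i,L}$. Let $\mathbf F_R(s)$ be the $n\times n$ matrix whose $(j,i)$ entry is $F_{E_j,R}(s,f_i)$.

**Invertibility at $s_0$.** By (4) and disjointness, there is $\vartheta\in(0,1)$, independent of $L$, such that $\rho_{E_j}\le\vartheta(L+1)$ on the support of $f_i$ whenever $i\ne j$. Let $R\ge\max(L+1,2/s_0)$. By (7), the off-diagonal entries of $\mathbf F_R(s_0)$ are $O(L^{1/2}e^{\vartheta s_0L})$, uniformly in $R$. By Lemma 7, the diagonal entries are at least $c_0e^{s_0L}$.

Fix $L$ so large that the off-diagonal entries have modulus at most $c_0e^{s_0L}/(2n)$. If $n=1$, take $L=1$.

**Passing to the limit.** For $y\in\mathbb C^n$ let $f_y=\sum y_if_i$ and $u_y=(H+s^2)^{-1}f_y$. By (7) with $P=L+1$,
$$|\mathbf F_R(s)y|^2\le C\sigma e^{2\sigma(L+1)}\big(\|u_y\|^2+|y|^2\big)\qquad(R\ge2/\sigma). \tag{10}$$
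By Montel's theorem and a diagonal argument, $\mathbf F_R$ converges locally uniformly in $D$ along some sequence $R\to\infty$. The limit $\mathbf F$ is holomorphic and satisfies (10). The matrix $\mathbf F(s_0)$ is strictly diagonally dominant, hence invertible. Since $D$ is connected, $\det\mathbf F$ does not vanish identically on any nonempty open subset of $D$.

**Boundary values.** Let $\boldsymbol\mu$ be the matrix spectral measure of $f_1,\dots,f_n$, defined by $\langle\boldsymbol\mu\,y,y\rangle=\mu_{f_y}$. For $\operatorname{Im}z>0$ put
$$\mathbf P(z)=\int\frac{\operatorname{Im}z}{|\lambda-z|^2}\,d\boldsymbol\mu(\lambda).$$
Let $k_0>a$, and consider the half-disc
$$D_0=\{s:\operatorname{Re}s>0,\ |s+ik_0|<k_0-a\}\subset D .$$
For $s=\sigma-ik\in D_0$ we have $k>a$ and $\operatorname{Im}(-s^2)=2\sigma k$. So $\langle\mathbf P(-s^2)y,y\rangle=2\sigma k\|u_y\|^2$, and (10) gives the matrix inequality
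$$\mathbf F(s)^*\mathbf F(s)\le C\big(\mathbf P(-s^2)+\sigma I\big),\qquad s\in D_0. \tag{11}$$

The right side is harmonic. Thus the entries of $\mathbf F$ belong to the Hardy class of exponent $2$ on $D_0$, and $\det\mathbf F$ is a nonzero function in the Nevanlinna class. Consequently $\mathbf F$ has nontangential limits $\mathbf F(-ik)$ almost everywhere on the open diameter of $D_0$, and $\log|\det\mathbf F(-ik)|$ is locally integrable there.

By Fatou's theorem, $\mathbf P(-(\sigma-ik)^2)\to\pi\boldsymbol\mu'(k^2)$ as $\sigma\downarrow0$, for almost every $k$. Hence (11) implies
$$|\det\mathbf F(-ik)|^2\le C\det\boldsymbol\mu'(k^2)\quad\text{a.e.}$$
Since $k_0>a$ is arbitrary,
$$\int_I\log\det\boldsymbol\mu'(\lambda)\,d\lambda>-\infty\quad\text{for every compact interval }I\subset(a^2,\infty). \tag{12}$$

So $\boldsymbol\mu'$ has rank $n$ almost everywhere on $(a^2,\infty)$, and the a.c. multiplicity of $H$ is at least $n$ there. As $n$ and $a$ are arbitrary, the multiplicity is infinite almost everywhere on $(0,\infty)$. The negative spectrum is discrete, so the a.c. part of $H$ is unitarily equivalent to $-\Delta$.

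For $n=1$, the function $f_1=f_{E_1,1}$ does not depend on $a$. So (12) also gives the logarithmic condition. ∎

## 5. From eigenvalues to (H1) and (H2)

Let $\Omega$ be open and $U\in L^\infty_{\rm loc}(\mathbb R^d)$ real. For $t>0$, let $N_\Omega(U;t)$ be the supremum of the dimensions of subspaces of $C_c^\infty(\Omega)$ on which $q_U[\varphi]<-t^2\|\varphi\|^2$ for $\varphi\neq0$. It increases with $\Omega$. Put
$$J_\Omega(U)=\int_0^\infty N_\Omega(U;t)^{1/d}\,dt .$$
If the Dirichlet operator $-\Delta+U$ on $\Omega$ is bounded below with discrete negative spectrum $\{\lambda_j\}$, then $N_\Omega(U;t)$ counts the $\lambda_j<-t^2$. In that case
$$J_\Omega(U)=\sum_j\big(j^{1/d}-(j-1)^{1/d}\big)|\lambda_j|^{1/2}\le\sum_jj^{1/d-1}|\lambda_j|^{1/2}. \tag{13}$$

Fix $\theta_*\in\mathbb S$ and $0<\delta\le1/20$. Write $\Sigma_t=\{\omega\in\mathbb S:|\omega-\theta_*|<t\}$ and $\Gamma_t=\Gamma(\Sigma_t)$.

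Assume that $q_U$ is bounded below on $C_c^\infty(\Omega)$. Call $t$ *admissible at $x\in\mathbb R^d$* if $0<t\le\delta(1+|x|)$ and
$$q_U[\varphi]\ge-t^{-2}\|\varphi\|^2\quad\text{for all }\varphi\in C_c^\infty(B(x,t)\cap\Omega).$$
The admissible numbers form an interval $(0,\ell(x)]$. This defines the length scale $\ell$.

**Lemma 8.**

1. *$\ell$ is $1$-Lipschitz and $\inf\ell>0$.*
2. *$q_U[\varphi]\ge-C_d\int\ell^{-2}|\varphi|^2$ for all $\varphi\in C_c^\infty(\Omega)$.*
3. *If $N_\Omega(U;t)<\infty$ for all $t>0$, then $\ell(x)\to\infty$ as $|x|\to\infty$.*
4. *If $\Gamma_{15\delta}\subset\Omega$ and $J_{\Gamma_{15\delta}}(U)<\infty$, then*
$$\int_{\Gamma_{3\delta}}\big(\ell^{-2}|x|^{1-d}+\ell^{-2d}\big)dx<\infty. \tag{14}$$

*Proof.* (1) If $t$ is admissible at $x$ and $t>|x-y|$, then $t-|x-y|$ is admissible at $y$. By semiboundedness, all sufficiently small $t$ are admissible at every point.

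(2) Choose a maximal family of disjoint balls $B(x_i,\ell_i/10)$, where $\ell_i=\ell(x_i)$. For every $x$ there is an $i$ with
$$|x-x_i|<\tfrac1{10}(\ell(x)+\ell_i)\le\tfrac1{10}(2\ell_i+|x-x_i|).$$
So the balls $B_i=B(x_i,\ell_i/4)$ cover $\mathbb R^d$. On $B(x_i,\ell_i/2)$ we have $\ell_i/2\le\ell\le3\ell_i/2$. By comparison of volumes, the balls $B(x_i,\ell_i/2)$ form a locally finite family whose overlap is bounded in terms of $d$.

Hence there are real $\chi_i\in C_c^\infty(B(x_i,\ell_i/2))$ with $\sum\chi_i^2=1$ and $\sum|\nabla\chi_i|^2\le C\ell^{-2}$. The claim follows from the admissibility of $\ell_i$ at $x_i$ and the localization formula
$$q_U[\varphi]=\sum_iq_U[\chi_i\varphi]-\int\sum_i|\nabla\chi_i|^2|\varphi|^2 .$$

(3) Otherwise some fixed $T$ is inadmissible at a sequence of points tending to infinity. This gives infinitely many disjoint balls of radius $T$, each supporting a $\varphi\in C_c^\infty(\Omega)$ with $q_U[\varphi]<-T^{-2}\|\varphi\|^2$. Then $N_\Omega(U;1/T)=\infty$.

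(4) The unit ball contributes a finite amount to (14). So consider only those $i$ for which $B_i$ contains a point $x\in\Gamma_{3\delta}$ with $|x|\ge1$. Then $\ell_i\le\frac43\ell(x)\le\frac83\delta|x|$. Every $y\in B(x_i,2\ell_i)$ satisfies $|y-x|<6\delta|x|$, and hence $|\hat y-\hat x|<12\delta$. Thus
$$B(x_i,2\ell_i)\subset\Gamma_{15\delta}.$$

If $\ell_i=\delta(1+|x_i|)$, then $\ell(x)\ge\frac35\delta(1+|x|)$ on $B_i$. The union of these balls contributes a finite amount to (14).

For $m\in\mathbb Z$, let $I_m$ be the set of remaining indices with $2^m\le\ell_i<2^{m+1}$, and let $n_m=\#I_m$. For $i\in I_m$, a number slightly larger than $\ell_i$ is inadmissible at $x_i$, although it is less than $\delta(1+|x_i|)$. So $B(x_i,2\ell_i)$ supports a test function with $q_U[\varphi]<-4^{-m-1}\|\varphi\|^2$.

The balls $B(x_i,\ell_i/10)$ are disjoint, so each $B(x_i,2\ell_i)$ with $i\in I_m$ meets a bounded number of the others with index in $I_m$. Selecting a disjoint subfamily gives
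$$n_m\le C\,N_{\Gamma_{15\delta}}(U;2^{-m-1}).$$
Since $N$ is nonincreasing in $t$,
$$\sum_m2^{-m}n_m^{1/d}\le C\,J_{\Gamma_{15\delta}}(U)<\infty. \tag{15}$$

The set $G_m=\bigcup_{i\in I_m}B_i$ has volume at most $Cn_m2^{md}$, and $\ell\ge2^{m-1}$ on it. Comparison with a centred ball gives $\int_G|x|^{1-d}dx\le C|G|^{1/d}$ for every measurable $G$. Therefore
$$\int_{G_m}\ell^{-2}|x|^{1-d}dx\le C\,2^{-m}n_m^{1/d},\qquad\int_{G_m}\ell^{-2d}dx\le C\big(2^{-m}n_m^{1/d}\big)^d .$$
Both are summable by (15). ∎

**Lemma 9.** *If $\ell(x)\to\infty$ as $|x|\to\infty$ and (14) holds, then $W=C_d\ell^{-2}$ satisfies (2) with $\Sigma=\Sigma_\delta$.*

*Proof.* Let $K=MC_d$. Since $g_M$ is bounded, only large $r$ matter. Since $\ell\to\infty$ and $\ell\le\delta(1+|x|)$, for large $r$ we have
$$\tau(\omega):=\frac{3\sqrt K}{\ell(r\omega)}+\frac{\ell(r\omega)}r<2\delta\quad\text{for all }\omega\in\mathbb S .$$

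Let $\theta\in\Sigma_\delta$ and suppose $g_M(r,\theta)>0$. Let the maximum in (2) be attained at $\omega_0$, and put $\ell_0=\ell(r\omega_0)$. Then
$$g_M(r,\theta)\le K\ell_0^{-2},\qquad|\omega_0-\theta|\le2\sqrt K/\ell_0 .$$
The cap $|\omega-\omega_0|<\ell_0/(2r)$ has measure at least $c(\ell_0/r)^{d-1}$. On it, $\ell_0/2\le\ell(r\omega)\le3\ell_0/2$. Hence $|\omega-\theta|\le\tau(\omega)$ on this cap, and the cap lies in $\Sigma_{3\delta}$. It follows that
$$g_M(r,\theta)\le C\int_{\Sigma_{3\delta}}\frac{r^{d-1}}{\ell(r\omega)^{d+1}}\,1_{\{|\omega-\theta|\le\tau(\omega)\}}\,d\omega .$$
Integrating in $\theta$ produces a factor at most $C\tau^{d-1}\le C\big(\ell^{1-d}+(\ell/r)^{d-1}\big)$. So
$$\int_{\Sigma_\delta}g_M(r,\theta)\,d\theta\le C\int_{\Sigma_{3\delta}}\big(r^{d-1}\ell(r\omega)^{-2d}+\ell(r\omega)^{-2}\big)d\omega .$$
By (14), this is integrable in $r$. ∎

**Proof of Theorem 1.** It suffices to prove the cone statement. The first statement follows by taking the cone to be $\mathbb R^d$ and using the symmetry between $V$ and $-V$.

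Translate so that the vertex of the cone is the origin. Choose $\theta_*$ and $\delta$ so that the cone contains $\Gamma_{15\delta}$. By (13) and monotonicity in the domain, $J_{\Gamma_{15\delta}}(\pm V)<\infty$.

Lemmas 8 and 9, with $U=V$ and $\Omega=\mathbb R^d$, give (H1) for $\Sigma=\Sigma_\delta$. Lemma 8, with $U=-V$ and $\Omega=\Gamma_{15\delta}$, gives (H2). Now apply Theorem 4. ∎

## 6. Sharpness: proof of Theorem 2

### The potential

For $m\ge0$, let $b_m$ be the largest integer power of $2$ not exceeding $\min\{2^{-m},\kappa_{2^{(m+2)d}}\}$. The sequence $b_m$ is nonincreasing, and Cauchy condensation gives $\sum2^mb_m=\infty$. Put $R_m=2^m/b_m$. These are powers of $2$, with $R_{m+1}\ge2R_m$ and $4^m\le R_m\le b_m^{-2}$.

Fix $m_0$ with $2^{-m_0}\sqrt d<1/4$. Define $\epsilon(r)=b_m$ for $R_m/2\le r<R_m$ and $m\ge m_0$, and $\epsilon(r)=0$ elsewhere. This function is constant on each interval $[n,n+1)$, and its values $\epsilon_n=\epsilon(n)$ satisfy
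$$\sum\epsilon_n^2=\infty,\qquad\epsilon_n\le n^{-1/2},\qquad\sum|\epsilon_{n+1}^2-\epsilon_n^2|<\infty. \tag{16}$$

Take a nonzero real $\beta\in C_c^\infty(0,1)$ with $|\beta|\le1/2$, and independent uniform random signs $\xi_n$. Put
$$\alpha(r)=\sum_{n\ge1}\xi_n\epsilon_n\beta(r-n),\qquad A(x)=\alpha(|x|)\hat x,$$
$$V=\operatorname{div}A+|A|^2=\alpha'+\alpha^2+\frac{d-1}r\alpha .$$
This potential is smooth and radial, and it tends to zero at infinity.

### The eigenvalues

For every choice of signs, integration by parts gives $q_V[\varphi]=\|\nabla\varphi-A\varphi\|^2\ge0$ and
$$q_{-V}[\varphi]\ge\tfrac12\|\nabla\varphi\|^2-3\|A\varphi\|^2\ge\tfrac12\|\nabla\varphi\|^2-\int\epsilon(|x|)^2|\varphi|^2 .$$

For $i\ge m_0$, divide $[-R_i,R_i]^d$ into $2^{(i+1)d}$ cubes of side $1/b_i$. Keep those that meet the shell $R_i/2\le|x|<R_i$. They lie in the annulus $R_i/4<|x|<2R_i$, and each point belongs to at most three of these annuli.

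Given $m\ge0$, require $\varphi$ to have mean zero on every kept cube with $i<m$. This imposes fewer than $2^{(m+1)d}$ linear conditions, and none if $m=0$. Poincaré's inequality on the cubes gives
$$\int\epsilon(|x|)^2|\varphi|^2\le\frac3{\pi^2}\|\nabla\varphi\|^2+b_m^2\|\varphi\|^2 .$$
So $q_{-V}[\varphi]\ge-b_m^2\|\varphi\|^2$ for such $\varphi$. By the min–max principle,
$$|\lambda_j^-|^{1/2}\le b_m\le\kappa_j\qquad\text{for }2^{(m+1)d}\le j<2^{(m+2)d},$$
and $|\lambda_j^-|^{1/2}\le b_0\le\kappa_j$ for $j<2^d$.

### Absence of a.c. spectrum

Separate variables and impose a Dirichlet condition at $r=1$ in each channel. This changes the resolvent in that channel by an operator of finite rank, and the part on $(0,1)$ has discrete spectrum. The centrifugal term and $(d-1)\alpha/r$ belong to $L^1(1,\infty)$. By the Birman–Kuroda theorem, they do not affect the a.c. spectrum.

It therefore suffices to show that, almost surely, the Dirichlet operators
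$$T_\pm=-\frac{d^2}{dr^2}\pm(\alpha'+\alpha^2)\quad\text{on }(1,\infty)$$
have no a.c. spectrum. Their negative spectra are discrete.

We use a theorem of Last and Simon [LS, Theorem 1.1, continuum version]. For a half-line Schrödinger operator with bounded potential and transfer matrices $\mathcal T_\lambda(r)$, the set
$$\Big\{\lambda:\ \liminf_{R\to\infty}\frac1R\int_1^R\|\mathcal T_\lambda(r)\|^2dr<\infty\Big\}$$
is an essential support of the a.c. spectrum.

Fix either sign, and write $U=\pm(\alpha'+\alpha^2)$. Fix $k>0$ such that $e^{4ik}\ne1$ and
$$\Lambda:=\Big|\int_0^1\beta(r)e^{-2ikr}dr\Big|^2>0 .$$
This excludes only countably many $k$. Let $\psi$ solve $-\psi''+U\psi=k^2\psi$ with $\psi(1)=0$ and $\psi'(1)=1$. Then $\zeta=\psi'+ik\psi$ never vanishes and satisfies
$$\zeta'=ik\zeta+\frac U{2ik}(\zeta-\bar\zeta).$$

On $[n,n+1]$, the potential is a translate of $\pm(t\beta'+t^2\beta^2)$ with $t=\xi_n\epsilon_n$. The map from $\zeta_n=\zeta(n)$ to $\zeta_{n+1}$ is real-linear with determinant one. Hence
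$$\zeta_{n+1}=e^{ik}\big(\mathsf a(t)\zeta_n+\mathsf b(t)\bar\zeta_n\big),\qquad|\mathsf a|^2-|\mathsf b|^2=1 .$$
The functions $\mathsf a,\mathsf b$ are smooth and independent of $n$, with $\mathsf a(0)=1$ and $\mathsf b(0)=0$. Differentiating the equation in $t$ at $t=0$ gives
$$|\mathsf b'(0)|^2=\Big|\frac1{2k}\int_0^1\beta'(r)e^{-2ikr}dr\Big|^2=\Lambda .$$

Put $z_n=\bar\zeta_n/\zeta_n$. Then $z_{n+1}=e^{-2ik}z_n+O(\epsilon_n)$. Taylor expansion gives constants $c_1,c_2,c_3\in\mathbb C$ such that
$$\begin{aligned}\log\Big|\frac{\zeta_{n+1}}{\zeta_n}\Big|&=\tfrac12\log(1+|\mathsf b|^2)+\operatorname{Re}\log\Big(1+\frac{\mathsf b}{\mathsf a}z_n\Big)\\&=\frac\Lambda2\epsilon_n^2+\xi_n\epsilon_n\operatorname{Re}(c_1z_n)+\epsilon_n^2\operatorname{Re}(c_2z_n+c_3z_n^2)+O(\epsilon_n^3).\end{aligned}\tag{17}$$

Let $S_N=\sum_{n\le N}\epsilon_n^2$, which tends to infinity. We sum (17) over $n\le N$ and treat the last three terms in turn.

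* Since $z_n$ depends only on the $\xi_i$ with $i<n$, the sums $\sum_{n\le N}\xi_n\epsilon_n\operatorname{Re}(c_1z_n)$ form a martingale. We have $\sum\epsilon_n^2/(1+S_n)^2<\infty$. By martingale convergence and Kronecker's lemma, these sums are $o(S_N)$ almost surely.
* For $l=1,2$, summation by parts and (16) give
$$(e^{-2ikl}-1)\sum_{n\le N}\epsilon_n^2z_n^l=\sum_{n\le N}\epsilon_n^2(z_{n+1}^l-z_n^l)+O\Big(\sum\epsilon_n^3\Big)=O(1).$$
* The errors $O(\epsilon_n^3)$ are summable by (16).

Thus $\log|\zeta_{N+1}|/S_N\to\Lambda/2>0$ almost surely. Since $U$ is bounded, $\|\mathcal T_{k^2}(r)\|\to\infty$ as $r\to\infty$. By Fubini's theorem, almost surely this holds for almost every $k>0$ and for both signs. The Last–Simon theorem then shows that $T_\pm$ have no a.c. spectrum. ∎

## 7. Proof of Corollary 3

(a) Monotonicity gives $|\lambda_j^\pm|\le Cj^{-1/\gamma}$. This implies (1) when $\gamma<d/2$.

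(b) We have
$$q_{\pm V}[\varphi]\ge\tfrac12\|\nabla\varphi\|^2-\int(2|A|^2+|V_1|)|\varphi|^2 .$$
The Lieb–Thirring inequality $\sum_j|\lambda_j(-\Delta-U)|^\gamma\le C\int U_+^{\gamma+d/2}$ holds for $d\ge2$ and $\gamma>0$. It gives the hypothesis of (a) with $\gamma=p-d/2$.

For the endpoints, apply Theorem 2 with $\kappa_j=j^{-1/d}/\log(j+1)$. Then $\sum|\lambda_j^\pm|^{d/2}\le\sum\kappa_j^d<\infty$. In the construction, $V_1=|A|^2$ and $2^mb_m=O(1/m)$, so
$$\int|A|^{2d}dx\le C\sum_mb_m^{2d}R_m^d=C\sum_m(2^mb_m)^d<\infty .$$
Thus both endpoint conditions hold, and neither operator has a.c. spectrum. ∎
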